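\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{C})}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\QF}{\mathrm{QF}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\DD}{\mathrm{DD}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{question}{Question}

\title[The boundary of quasi-Fuchsian space]{Mapping class group dynamics, degenerate surface groups and the boundary of quasi-Fuchsian space}
\author{Claude}
\date{Autonomous unpublished manuscript}

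\begin{document}

\begin{abstract}
We prove that for every orientable surface of finite type, the boundary of quasi-Fuchsian space has Lebesgue measure zero in the character variety. In other words, the discrete and faithful representations which are not quasi-Fuchsian are negligible. The proof uses the mapping class group as a volume-preserving renormalisation. We deduce that the boundary of almost every Bers slice has measure zero, and that the boundary of every one-dimensional Bers slice has zero area.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the typical behaviour of a Kleinian surface group.

\vspace{3mm}

\noindent Let $S$ be a connected oriented surface of finite type whose Teichm\"uller space $\T$ has complex dimension $m\geq 1$, with $\chi(S)<0$. A \textit{Kleinian surface group} is a discrete and faithful representation $\pi_1(S)\to\PSL$ which sends peripheral elements to parabolics. Their conjugacy classes form a closed subset $\AH$ of a complex manifold $X$ of dimension $2m$, the character variety. By the work of Thurston and Bonahon, a Kleinian surface group is of one of four kinds:

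\begin{itemize}
\item it is \textit{quasi-Fuchsian}, that is, quasiconformally conjugate to a Fuchsian group;
\item it has an \textit{accidental parabolic};
\item it is \textit{singly degenerate}, and its domain of discontinuity is a single disc;
\item it is \textit{doubly degenerate}, and its limit set is the whole sphere.
\end{itemize}

\noindent The quasi-Fuchsian groups are the structurally stable ones \cite{Sullivan2}, and they form an open set $\QF\subset X$. One can ask whether they are typical in $\AH$ in the sense of topology, or in the sense of measure. The topological question goes back to Bers \cite{Bers}. After decisive progress by Bromberg and Brock--Bromberg \cite{Bromberg,BB}, it was settled as a consequence of the ending lamination theorem.

\begin{theorem}[Density theorem, Brock--Canary--Minsky \cite{BCM}]
\label{density}
The set $\AH$ is the closure of $\QF$.
\end{theorem}

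\noindent So the last three kinds of groups make up the boundary $\partial\QF$, a nowhere dense set. This gives no information on its measure. Groups with accidental parabolics lie on countably many hypersurfaces, as Bers observed, but degenerate groups are not detected by any such equation. The set $\AH$ is also known to be wild: it fails to be locally connected for the punctured torus and for closed surfaces \cite{Bromberg2,Magid}. In Sullivan's dictionary, the problem of the measure of $\partial\QF$ is a counterpart of the problem of the area of the boundary of the Mandelbrot set. To the best of our knowledge it had not been solved for any surface, including the punctured torus. We solve it for all of them.

\begin{theorem}
\label{main}
The boundary $\partial\QF=\AH\setminus\QF$ has Lebesgue measure zero in $X$. Consequently, almost every representation in $X$ either is quasi-Fuchsian or has dense image in $\PSL$.
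\end{theorem}

\noindent Each $Y\in\T$ determines an embedding of Teichm\"uller space as a bounded domain $B_Y\subset\C^m$, the \textit{Bers slice}. Theorem \ref{main} has the following consequence.

\begin{theorem}
\label{slices}
For almost every $Y\in\T$, the boundary of $B_Y$ has Lebesgue measure zero in $\C^m$. If $S$ is a once-punctured torus or a four-punctured sphere, this holds for every $Y$.
\end{theorem}

\noindent The strategy comes from a different subject. Ghazouani \cite{Ghazouani} proved that the vertical foliation of almost every dilation torus with two singularities is Morse--Smale. His renormalisation preserves a smooth measure of infinite mass. He shows that the `cusp' of the moduli space has finite volume, so that the orbits which get lost in it are negligible, and he zooms in along the remaining exceptional orbits to see that they do not start at density points. We carry out this plan for the action of the mapping class group on $X$, which preserves Goldman's volume. We define a cusp $\Cu\subset X$ of finite volume which is visited infinitely often by the orbit of every degenerate group. Then

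\begin{itemize}
\item singly degenerate groups wander under the action, so they form a null set;
\item doubly degenerate groups are almost surely recurrent, and zooming in at a typical density point would produce a deformation forbidden by Sullivan's rigidity theorem.
\end{itemize}

\noindent Several other ideas are borrowed. The view of mapping classes as renormalisation operators is due to McMullen \cite{McMullen}. The hyperbolicity of the doubly degenerate fixed points of pseudo-Anosov classes is studied there and by Kapovich \cite{Kapovich}, and the topological dynamics on $\partial\QF$ by Souto and Storm \cite{SS}. We obtain expansion from the Weitzenb\"ock formula behind Calabi--Weil rigidity, in the spirit of Hodgson--Kerckhoff \cite{HK} and of the inflexibility theorem of Brock--Bromberg \cite{BB2}. That hyperbolicity should force measure zero is the principle of Bowen--Ruelle \cite{BR}, which Lyubich \cite{Lyubich} applied to the renormalisation of real quadratic maps. The difficulty here is that degenerate manifolds may contain arbitrarily short geodesics, so that the dynamics is not confined to a compact set. The volume estimate takes the place of compactness.

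\vspace{3mm}

\paragraph*{\bf Outline of the article}
Sections \ref{groups} and \ref{variety} contain the classical results we rely on, and the definition of $\Cu$. In Section \ref{geometry} we locate inside the hyperbolic $3$-manifold the visits of an orbit to $\Cu$, and we prove an expansion property. In Section \ref{volume} we show that $\Cu$ has finite volume, with a logarithmic moment. Section \ref{dynamics} gives a criterion for a group not to be a density point of $\AH$, followed by the proofs of Theorems \ref{main} and \ref{slices}.

\section{Kleinian surface groups}
\label{groups}

We write $\pi=\pi_1(S)$ and fix a finite generating set of $\pi$. Points of $\T$ are regarded as marked hyperbolic surfaces of finite area. Simple closed curves are always essential and non-peripheral.

\subsection{Ends}

Let $\AH^\circ\subset\AH$ be the set of groups without accidental parabolics, meaning that every non-trivial non-peripheral element is loxodromic. For $\rho\in\AH^\circ$, put $M=\Hy/\rho(\pi)$, and let $\alpha^*$ be the closed geodesic of $M$ representing a curve $\alpha$. Fix $\epsilon_0>0$ smaller than the Margulis constant. Let $M^0$ be the complement in $M$ of the open $\epsilon_0$-thin neighbourhoods of the cusps, and let $S^0$ be the complement in $S$ of small open discs about the punctures. If $S$ is closed then $M^0=M$.

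\begin{theorem}[Thurston \cite{Thurston}, Bonahon \cite{Bonahon}]
\label{tame}
For $\rho\in\AH^\circ$ there is a homeomorphism $(S\times\R,S^0\times\R)\to(M,M^0)$ inducing $\rho$. Each of the two ends of $M^0$ is either geometrically finite or degenerate. In the second case there are simple closed curves $\alpha_i$ whose geodesics $\alpha_i^*$ exit that end.
\end{theorem}

\noindent Counting degenerate ends gives a partition into Borel sets
$$\AH^\circ=\QF\sqcup\SD\sqcup\DD.$$
For $\rho\in\SD$, the conformal boundary of $M$ is a marked Riemann surface. After reversing its orientation if necessary, it is a point $Y(\rho)\in\T$. For $\rho\in\DD$ the limit set is the whole sphere.

\subsection{Lipschitz surfaces}

\begin{defi}
A Lipschitz surface in $M$ is a $1$-Lipschitz map $f:Y\to M$ inducing $\rho$, where $Y\in\T$. We write $\rho\prec Y$ if there is such a map.
\end{defi}

\begin{theorem}[Thurston {\cite[Chapter 9]{Thurston}}, Canary \cite{Canary}]
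\label{interpolation}
Let $\rho\in\AH^\circ$ and let $\alpha,\alpha'$ be simple closed curves. There are a continuous path $(Y_t)_{t\in[0,1]}$ in $\T$ and Lipschitz surfaces $f_t:Y_t\to M$ such that $\alpha^*\subset f_0(Y_0)$ and $\alpha'^*\subset f_1(Y_1)$.
\end{theorem}

\noindent This is the interpolation theorem for simplicial hyperbolic surfaces; see also \cite[Section 4]{Brock}. These surfaces have curvature at most $-1$. One takes for $Y_t$ the hyperbolic metric in the same conformal class, which is larger by the Ahlfors--Schwarz lemma.

\section{The character variety and the action of the mapping class group}
\label{variety}

\subsection{The invariant measure}

Embed the affine variety $\mathrm{Hom}(\pi,\PSL)/\!/\PSL$ in some $\C^N$. The classes of Zariski dense representations sending peripheral elements to parabolics form a complex submanifold of dimension $2m$. We let $X$ be its component containing $\QF$. The set $\AH$ is closed in $\C^N$ \cite{Jorgensen}, and it lies in $X$ by Theorem \ref{density}. Points and tangent vectors of $X$ are measured with the Euclidean norm of $\C^N$.

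The tangent space $T_\rho X$ consists of the classes in $H^1(\pi,\mathrm{Ad}\,\rho)$ which vanish on the peripheral subgroups. Equivalently, the squared traces of the peripheral elements have zero derivative along them. Goldman's holomorphic symplectic form $\Omega$ on $X$ is invariant under the mapping class group \cite{Goldman,GHJW}. Its volume
$$\mu=|\Omega^m\wedge\overline{\Omega}{}^m|$$
is therefore an invariant measure in the Lebesgue class. For non-trivial non-peripheral $\gamma$, the holomorphic function $\tr^2\rho(\gamma)-4$ does not vanish on $\QF$. Hence
\begin{equation}
\label{accidental}
\mu(\AH\setminus\AH^\circ)=0.
\end{equation}

We fix a torsion-free subgroup $\Gamma$ of finite index in the mapping class group, with identity $e$. Each element of $\Gamma$ acts on $X$ as the restriction of a polynomial map of $\C^N$. Since $\Gamma$ acts freely on $\T$, the fixed set in $X$ of any $g\neq e$ is a proper analytic subset. So $\Gamma$ acts freely outside a null set.

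\subsection{Rigidity}

The next lemma is a standard consequence of Sullivan's theorem \cite{Sullivan} that a finitely generated Kleinian group has no invariant measurable line field on its limit set.

\begin{lemma}
\label{rigid}
Let $G$ be a holomorphic map from the unit ball of $\C^{2m}$ to $\C^N$, with values in $\AH$. If $G(0)\in\DD$, then $G$ is constant.
\end{lemma}

\begin{proof}
Restrict $G$ to a small disc about $0$ in a complex line, and lift it to a holomorphic family of representations $\rho_w$. For $\gamma\neq1$ the function $\tr^2\rho_w(\gamma)$ omits $[0,4)$. By the open mapping theorem it is either constant or omits $4$ as well. Thus loxodromic elements remain loxodromic. Their fixed points move holomorphically, and distinct ones never collide, because two loxodromic elements of a torsion-free discrete group share a fixed point only if they commute. At $w=0$ these points are dense in the sphere. By the $\lambda$-lemma \cite{MSS}, $\rho_w$ is conjugate to $\rho_0$ by a quasiconformal homeomorphism, which is a M\"obius map by Sullivan's theorem.
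\end{proof}

\subsection{Siegel sets and the cusp}

Let $P$ be a pants decomposition, with Fenchel--Nielsen coordinates $(\ell_i,\theta_i)$ normalised so that a Dehn twist adds $2\pi$ to $\theta_i$. Given $L>0$, the associated \textit{Siegel set} is the open subset of $\T$ where $\ell_i<L$ and $|\theta_i|<2\pi$ for all $i$.

\begin{theorem}[Bers \cite{Bers2}, Harvey \cite{Harvey}]
\label{siegel}
For $L$ large there are Siegel sets $\D_1,\dots,\D_k$, with pants decompositions $P_1,\dots,P_k$, whose $\Gamma$-translates cover $\T$. The set
$$\Sigma=\{s\in\Gamma \mid s\D_i\cap\D_j\neq\emptyset\text{ for some }i,j\}$$
is finite.
\end{theorem}

\noindent The first assertion is the existence of the Bers constant. The second holds because Siegel sets are relatively compact in Harvey's bordification of $\T$, on which $\Gamma$ acts properly.

\begin{defi}
The cusp is the Borel set $\Cu=\Cu_1\cup\dots\cup\Cu_k$, where
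$$\Cu_j=\{\rho\in\AH^\circ \mid \rho\prec Y\text{ for some }Y\in\D_j\}.$$
A visit of $\rho\in\AH^\circ$ is a pair $b=(g,j)$ with $g\in\Gamma$ and $g\rho\in\Cu_j$. The set of visits is denoted by $V(\rho)$.
\end{defi}

\noindent For $b=(g,j)$ we put $b\rho=g\rho$, $\D_b=g^{-1}\D_j$ and $P_b=g^{-1}P_j$. Thus $b$ is a visit if and only if $\rho\prec Y$ for some $Y\in\D_b$.

\section{The geometry of degenerate ends}
\label{geometry}

In this section $\rho\in\AH^\circ$. We call the two ends of $M^0$ negative and positive.

\subsection{Walls}

\begin{defi}
A wall is a compact connected subset of $M^0$ which meets every proper path in $M^0$ going from one end to the other.
\end{defi}

\noindent The complement of a wall $K$ in $M^0$ has two unbounded components $U^-(K)$ and $U^+(K)$, one for each end. We write $K<K'$ if $K'\subset U^+(K)$. In that case $K\cup U^-(K)$ is connected and misses $K'$, so it lies in $U^-(K')$. Similarly $K'\cup U^+(K')\subset U^+(K)$. It follows that $<$ is a strict partial order. Two disjoint walls $K,K'$ are always comparable, because $K'$ must meet the connected set $U^-(K)\cup K\cup U^+(K)$.

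\begin{proposition}
\label{walls}
One can attach to each visit $b\in V(\rho)$ a wall $K(b)$, depending only on $M$ and on the curves of $P_b$ in $M$, with the following properties.
\begin{enumerate}
\item If $f:Y\to M$ is a Lipschitz surface with $Y\in\D_b$, then $f(Y)\cap M^0$ is non-empty and contained in $K(b)$.
\item For $\alpha\in P_b$, the geodesic $\alpha^*$ lies within a uniform distance of $K(b)$.
\item A compact set meets $K(b)$ for only finitely many $b\in V(\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a hyperbolic pair of pants with at least one boundary geodesic, all of length at most $L$, and possibly with cusps. Removing the standard collars and cusp neighbourhoods leaves a connected set of bounded diameter. So there is a uniform $L'\geq L$ with two properties. Every point outside the $\epsilon_0$-thin cusp neighbourhoods lies on a loop of length at most $L'$ homotopic to some boundary geodesic. Moreover some point lies on such a loop for each boundary geodesic.

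For a simple closed curve $\alpha$, let $N(\alpha)\subset M$ be the projection of
$$\{x\in\Hy \mid d(x,\rho(\alpha)x)\leq L'\}.$$
As $\rho(\alpha)$ is loxodromic, $N(\alpha)$ is compact and connected, and it contains $\alpha^*$ unless it is empty. It lies within distance $L'$ of $M^0$, since a loop homotopic to $\alpha$ cannot stay in a cusp. By discreteness, a compact set meets only finitely many $N(\alpha)$. We define $K(b)$ as the image of $\bigcup_{\alpha\in P_b}N(\alpha)$ under the nearest point retraction $M\to M^0$.

Let $f:Y\to M$ be a Lipschitz surface with $Y\in\D_b$. By the choice of $L'$, the sets $N(\alpha)$, $\alpha\in P_b$, are non-empty, and two of them meet whenever the curves bound a common pair of pants. So $K(b)$ is compact and connected, and (2) holds. The map $f$ sends the $\epsilon_0$-thin cusps of $Y$ into those of $M$, which gives $f(Y)\cap M^0\subset K(b)$. Horoballs are convex, so the geodesic homotopy from $f$ to the level surface $S\times\{0\}$ keeps a neighbourhood of the punctures outside $M^0$. Therefore $f$ has intersection number $\pm1$ with every proper path in $M^0$ joining the two ends. This proves (1), and shows that $K(b)$ is a wall.

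Suppose that $K(b)$ meets a given compact set. Then one curve of $P_b$ belongs to a fixed finite set. Passing from each pair of pants to the adjacent ones, we see that there are finitely many possibilities for $P_b$. Fix one, and write $b=(g,j)$. The curves of $P_b$ are at least as long on $Y$ as in $M$, so $gY$ lies in a fixed compact subset of $\T$. Let $\gamma_1,\dots,\gamma_q$ be fixed curves filling $S$, and let $\alpha\in P_b$. Each $g^{-1}\gamma_i$ is represented on $Y$ by a loop of bounded length meeting the geodesic $\alpha$, hence in $M$ by a loop of bounded length meeting $N(\alpha)$. This leaves finitely many possibilities for the curves $g^{-1}\gamma_i$, and so for $g$.
\end{proof}

\noindent For $a\in\Gamma$, the groups $\rho$ and $a\rho$ have the same quotient manifold. The wall of the visit $(g,j)$ of $\rho$ is the wall of the visit $(ga^{-1},j)$ of $a\rho$. Whether two given walls meet, and whether one separates two others, are Borel conditions on $\rho$.

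\begin{lemma}
\label{chain}
Every neighbourhood of a degenerate end contains $K(b)$ for infinitely many visits $b$. If $\rho\in\DD$ and $U^-,U^+$ are neighbourhoods of the two ends, there are visits $b_i=(g_i,j_i)$, $0\leq i\leq p$, such that
$$K(b_0)\subset U^-,\qquad K(b_p)\subset U^+,\qquad K(b_i)\cap K(b_{i+1})\neq\emptyset,\qquad g_{i+1}g_i^{-1}\in\Sigma.$$
\end{lemma}

\begin{proof}
We may take $U^\pm$ disjoint and open. By Proposition \ref{walls}(3), all but finitely many $K(b)$ lie in $U^-$ or in $U^+$. Hence any $K(b)$ containing a point far enough out in an end lies in the corresponding neighbourhood. By Theorems \ref{interpolation} and \ref{siegel} and Proposition \ref{walls}(1), for every simple closed curve $\alpha$ the set $\alpha^*\cap M^0$ is contained in some $K(b)$. With Theorem \ref{tame} this gives the first assertion.

For the second, apply Theorem \ref{interpolation} to curves whose geodesics are far out in the two ends. Subdivide $[0,1]$ into closed intervals such that $Y_t$ stays in a single open set $\D_{b_i}$ on the $i$-th interval. At a subdivision point $t$ we have $Y_t\in\D_{b_i}\cap\D_{b_{i+1}}$. So $g_{i+1}g_i^{-1}\in\Sigma$, and both walls contain $f_t(Y_t)\cap M^0$.
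\end{proof}

\subsection{Infinitesimal deformations}

Let $E\to M$ be the flat bundle with fibre $\mathfrak{sl}(2,\C)$ and holonomy $\mathrm{Ad}\,\rho$, so that $H^1(\pi,\mathrm{Ad}\,\rho)$ is the de Rham group $H^1(M,E)$. A Hermitian norm on $\mathfrak{sl}(2,\C)$ invariant under $\mathrm{SU}(2)$ gives an equivariant family of norms $|\cdot|_x$, $x\in\Hy$. This is the canonical metric of $E$.

\begin{theorem}[Weil, Matsushima--Murakami \cite{MM}; see {\cite[Section 1]{HK}}]
\label{gap}
There is $c>0$ such that every smooth compactly supported $E$-valued form $\omega$ of degree $1$ or $2$ on a hyperbolic $3$-manifold satisfies
$$\|d\omega\|_{L^2}^2+\|d^*\omega\|_{L^2}^2\geq c\,\|\omega\|_{L^2}^2.$$
\end{theorem}

\noindent The statement in degree $2$ follows from the one in degree $1$ by Hodge duality, since $E$ is self-dual. As $M$ is complete, the Laplacian $\Delta$ is essentially self-adjoint, so it is invertible on $L^2$ forms of degree $2$. We use this as follows: \textit{every smooth closed compactly supported $E$-valued $2$-form $\beta$ has a smooth primitive in $L^2$}, namely $d^*\Delta^{-1}\beta$.

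\begin{lemma}
\label{cocycle}
For $R,\epsilon>0$ there is $C$ with the following property. Let $x\in\Hy$ project to a point $\bar x\in M$ of injectivity radius at least $\epsilon$, and let $\omega$ be a closed $E$-valued $1$-form. Then $[\omega]$ is represented by a cocycle $z$ such that
$$|z(\gamma)|_x\leq C\,\|\omega\|_{L^2(B(\bar x,R+1))}\qquad\text{whenever }d(x,\rho(\gamma)x)\leq R.$$
\end{lemma}

\begin{proof}
Write the lift of $\omega$ as $dF$, where $F:\Hy\to\mathfrak{sl}(2,\C)$ has mean zero on $B(x,R+1)$. On this ball the norms $|\cdot|_y$ are uniformly comparable, and the projection to $M$ has bounded multiplicity. By the Poincar\'e inequality, the $L^2$ norm of $F$ on the ball is at most a constant times $\|\omega\|_{L^2(B(\bar x,R+1))}$. The cocycle $z(\gamma)=F(\rho(\gamma)y)-\mathrm{Ad}\,\rho(\gamma)F(y)$ does not depend on $y$. Averaging over $y\in B(x,1)$ gives the estimate.
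\end{proof}

\noindent We can now show that every tangent vector is expanded in the direction of at least one end. When $a\rho\in\Cu_1$ we write $K(a)$ for $K(a,1)$. Nothing is assumed about the geometry of $M$ between the three walls in the statement.

\begin{proposition}
\label{expansion}
Let $A_0\subset\Cu_1\cap\DD$ be compact and let $\rho\in A_0$. There is a finite set $\Phi\subset\Gamma$ with the following property. If $a,a'\in\Gamma\setminus\Phi$ satisfy $a\rho,a'\rho\in A_0$ and $K(a')<K(e)<K(a)$, then
$$|v|\leq\tfrac14\big(|Da(v)|+|Da'(v)|\big)\qquad\text{for all }v\in T_\rho X.$$
\end{proposition}

\begin{proof}
Let $I^+$ (resp.\ $I^-$) be the set of $a\in\Gamma$ with $a\rho\in A_0$ and $K(a)>K(e)$ (resp.\ $K(a)<K(e)$). We claim that every $u\in T_\rho X$ is a sum $u^++u^-$ of vectors of $T_\rho X$ such that
\begin{equation}
\label{decay}
|Da(u^\pm)|\longrightarrow0\quad\text{as $a$ leaves the finite subsets of }I^\pm.
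\end{equation}

Since $u$ vanishes on peripheral subgroups, it is represented by a closed form $\omega$ supported in $M^0$. Let $\chi$ be a smooth function on $M$ which, on $M^0$, equals $0$ near the negative end and $1$ near the positive end. The closed form $d\chi\wedge\omega$ has compact support, so it equals $d\eta$ with $\eta$ smooth and in $L^2$. The forms
$$\omega^+=(1-\chi)\omega+\eta,\qquad\omega^-=\chi\omega-\eta$$
are closed, and their classes $u^\pm$ add up to $u$. We have $\omega^+=\eta$ near the positive end of $M^0$ and outside $M^0$. Hence, for fixed $R$,
\begin{equation}
\label{tail}
\|\omega^+\|_{L^2(B(\bar x,R+1))}\longrightarrow0
\end{equation}
when $\bar x$ stays within bounded distance of $M^0$ and exits the positive end.

Let $\gamma$ be a primitive peripheral element, and let $\bar x$ exit the positive end along the corresponding component of $\partial M^0$. It has injectivity radius bounded below, and a lift $x$ which $\rho(\gamma)$ moves a bounded distance. By Lemma \ref{cocycle}, the derivative of $\tr^2\rho(\gamma)$ along $u^+$ is at most a constant times the norm in \eqref{tail}, so it is zero. Thus $u^+$, and with it $u^-$, belongs to $T_\rho X$.

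Now let $a\in I^+$. As $A_0$ is compact, there is a point $x_a\in\Hy$ which is moved at most a distance $R$ by the images of the generators under $a\rho$, with $R$ independent of $a$. These elements generate a non-elementary group, so the injectivity radius at $\bar x_a$ is bounded below, by the Margulis lemma. A fixed curve of $P_1$ is a fixed word in the generators, and its translation length is bounded below on $A_0$. So $x_a$ is at bounded distance from the axis of its image under $a\rho$. By Proposition \ref{walls}(2), $\bar x_a$ is at bounded distance from $K(a)$, and by (3) it exits the positive end as $a$ leaves the finite subsets of $I^+$.

Conjugate $a\rho$ so that $x_a$ becomes a fixed origin. The resulting representations stay in a compact subset of $\mathrm{Hom}(\pi,\PSL)$. By Lemma \ref{cocycle} and \eqref{tail}, $Da(u^+)$ is represented by a cocycle whose values on the generators tend to $0$. This proves \eqref{decay} for $u^+$. The case of $u^-$ is symmetric.

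Choose finitely many $u_i\in T_\rho X$ such that $|v|\leq\max_i|\Omega(v,u_i)|$ for all $v$. The form $\Omega$ is invariant, and its norm on $A_0$ is at most some $C$. Therefore
$$|\Omega(v,u_i)|\leq C\,|Da(v)|\,|Da(u_i^+)|+C\,|Da'(v)|\,|Da'(u_i^-)|,$$
and the proposition follows from \eqref{decay}.
\end{proof}

\section{Volume of the cusp}
\label{volume}

This section contains the one computation of the article. It is a complex version of the proof, by Fenchel--Nielsen coordinates, that moduli space has finite Weil--Petersson volume.

\begin{theorem}
\label{finitevolume}
We have $\displaystyle\int_{\Cu}\log(2+|\rho|)\,d\mu(\rho)<\infty$. In particular $\mu(\Cu)<\infty$.
\end{theorem}

\noindent It is enough to treat one $\Cu_j$. We write $P_j=\{\alpha_1,\dots,\alpha_m\}$.

\subsection{Complex lengths and twists}

Consider the open subset of $X$ where the $\rho(\alpha_i)$ are loxodromic and the restriction of $\rho$ to each pair of pants is Zariski dense. It contains $\AH^\circ$. Let $\lambda_i\in\C/2\pi i\Z$ be the complex length of $\rho(\alpha_i)$, with $\mathrm{Re}\,\lambda_i>0$, and put $\lambda=(\lambda_1,\dots,\lambda_m)$.

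The group $(\C/2\pi i\Z)^m$ acts on this set by complex twists: the parameter $\tau_i$ changes the gluing along $\alpha_i$ by the element of complex length $\tau_i$ in the centraliser of $\rho(\alpha_i)$. Given $\lambda$, there are at most two conjugacy classes for the restriction to each pair of pants. So each fibre of $\lambda$ consists of a bounded number of twist orbits. By Goldman's theorem \cite{Goldman2}, the twist flows are, up to a constant factor, the Hamiltonian flows of the commuting functions $\lambda_i$. Hence in local coordinates $(\lambda,\tau)$ the measure $\mu$ is a fixed multiple of Lebesgue measure.

\subsection{Computation of the volume}

Let $\rho\in\Cu_j$, with $\rho\prec Y$ and $Y\in\D_j$. Then $0<\mathrm{Re}\,\lambda_i\leq\ell_Y(\alpha_i)<L$, so $\lambda$ ranges over a bounded set. Put
$$h(\lambda)=1+\max_i|\log\mathrm{Re}\,\lambda_i|.$$
Below, $C$ denotes constants independent of $\rho$. On $Y$ the twists are bounded and the collars of the $\alpha_i$ have width at most $Ch$. So the generators of $\pi$ are represented by loops of length at most $Ch$ at a common base point. It follows that their images under $\rho$ move some point $x\in\Hy$ by at most $Ch$. After conjugation they have matrix entries at most $e^{Ch}$, and therefore
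\begin{equation}
\label{size}
\log(2+|\rho|)\leq Ch(\lambda).
\end{equation}

We now bound the twists. Fix $i$ and a lift of $\alpha_i$ to the universal cover of $S$. The two lifted pairs of pants adjacent to it have stabilisers $\langle\alpha_i,\beta\rangle$ and $\langle\alpha_i,\beta'\rangle$, for some fixed $\beta,\beta'\in\pi$. If $\delta$ is the distance from $x$ to the axis of $\rho(\alpha_i)$, then
$$\sinh\tfrac12d(x,\rho(\alpha_i)x)\geq\cosh\delta\,\sinh\tfrac12\mathrm{Re}\,\lambda_i,$$
so $\delta\leq Ch$. The projection of $x$ to the axis is thus moved at most $Ch$ by $\rho(\beta)$ and $\rho(\beta')$. Taking this projection as the origin, we can write
$$\rho(\alpha_i)=\pm\begin{pmatrix}e^{\lambda_i/2}&0\\0&e^{-\lambda_i/2}\end{pmatrix},\qquad
\rho(\beta)=\pm\begin{pmatrix}*&p\\q&*\end{pmatrix},\qquad
\rho(\beta')=\pm\begin{pmatrix}*&p'\\q'&*\end{pmatrix},$$
with $|p|,|q|,|p'|,|q'|\leq e^{Ch}$. Put
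$$\kappa=\tr[\rho(\alpha_i),\rho(\beta)]-2=-4pq\sinh^2(\lambda_i/2),$$
and define $\kappa'$ in the same way with $\beta'$. These numbers are non-zero, since the two subgroups have irreducible images. As $\sinh(\lambda_i/2)$ is bounded, we get $|p|\geq|\kappa|e^{-Ch}$ and $|q'|\geq|\kappa'|e^{-Ch}$. Thus
\begin{equation}
\label{twist}
\big|\log|pq'|\big|\leq Ch+\big|\log|\kappa|\big|+\big|\log|\kappa'|\big|.
\end{equation}
The number $\log|pq'|$ is unchanged under diagonal conjugation, so it depends only on the class of $\rho$. Twisting by $\tau$ adds $\pm\mathrm{Re}\,\tau_i$ to it.

By the Fricke identity, $\kappa=t_1^2+t_2^2+t_3^2-t_1t_2t_3-4$, where each boundary trace $t_l$ of the pair of pants is $\pm2$ or of the form $\pm2\cosh(\lambda_r/2)$. Choosing $\mathrm{Im}\,\lambda_r\in[0,2\pi)$, we see that all the numbers $\kappa,\kappa'$ are values at $\lambda$ of finitely many entire functions, none identically zero. Let $H(\lambda)$ be the sum of $h(\lambda)$ and of the absolute values of the logarithms of their moduli. Every power of $H$ is integrable on bounded sets.

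By \eqref{twist}, on each twist orbit the set $\Cu_j$ confines every $\mathrm{Re}\,\tau_i$ to an interval of length $CH(\lambda)$, while $\mathrm{Im}\,\tau_i$ ranges over a circle. With \eqref{size} we obtain
$$\int_{\Cu_j}\log(2+|\rho|)\,d\mu\leq C\int_{((0,L)\times[0,2\pi))^m}H(\lambda)^{m+1}\,d\mathrm{Leb}(\lambda)<\infty.$$
This proves Theorem \ref{finitevolume}. \qed

\section{Dynamics of the mapping class group}
\label{dynamics}

By \eqref{accidental}, we have to show that $\SD$ and $\DD$ are null. For $\SD$ this follows at once from the finiteness of the volume. For $\DD$ there are two steps:

\begin{itemize}
\item a group is not a density point of $\AH$ if its orbit is expanded quickly compared with the size of its excursions into the cusp;
\item if $\DD$ had positive measure, Theorem \ref{finitevolume} would provide a set of positive measure of such groups.
\end{itemize}

\subsection{Singly degenerate groups}

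\begin{proposition}
\label{singly}
The set $\SD$ has measure zero.
\end{proposition}

\begin{proof}
Let $Q\subset\T$ be compact and put $\SD_Q=\{\rho\in\SD\mid Y(\rho)\in Q\}$. The map $\rho\mapsto Y(\rho)$ is Borel and equivariant, and $\Gamma$ acts properly on $\T$. So each point lies in at most $C$ of the translates $g\,\SD_Q$, for some $C$. By invariance of $\mu$,
$$\int_{\SD_Q}\#V(\rho)\,d\mu=\sum_j\sum_{g\in\Gamma}\mu(g\,\SD_Q\cap\Cu_j)\leq C\sum_j\mu(\Cu_j)<\infty.$$
But $V(\rho)$ is infinite for every $\rho\in\SD$, by Lemma \ref{chain}. Hence $\mu(\SD_Q)=0$.
\end{proof}

\subsection{Density points of the set of discrete groups}

Let $\Sigma'\subset\Gamma$ be finite, and extend its elements to polynomial maps of $\C^N$. For suitable $C,q\geq1$, each of them is $\Lambda(x)$-Lipschitz on the closed unit ball centred at any $x\in\C^N$, where
$$\Lambda(x)=C(2+|x|)^q.$$
By Theorem \ref{finitevolume}, $\log\Lambda$ is integrable on $\Cu$. A \textit{$\Sigma'$-path} is a sequence $e=g_0,g_1,\dots,g_p$ in $\Gamma$ with $g_{i+1}g_i^{-1}\in\Sigma'$ for all $i$. The following criterion is a rescaling argument in the manner of Zalcman \cite{Zalcman}, in which the centre is kept fixed.

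\begin{lemma}
\label{criterion}
Let $\rho\in\DD$, let $Z\subset\DD$ be compact and let $\epsilon>0$. Suppose that for infinitely many $n$ there is a $\Sigma'$-path $g_0,\dots,g_p$ such that
$$\|D_\rho g_p\|\geq2^n\qquad\text{and}\qquad\epsilon p+\sum_{i<p,\ g_i\rho\notin Z}\log\Lambda(g_i\rho)\leq\frac n2.$$
Then $\rho$ is not a Lebesgue density point of $\AH$.
\end{lemma}

\begin{proof}
Identify a neighbourhood of $\rho$ holomorphically with the unit ball of $\C^{2m}$, with $\rho$ at the origin. For $g\in\Gamma$ let $r(g)$ be the largest $r\leq1$ such that $|gz-g\rho|\leq1$ for all $|z|<r$. The Schwarz lemma gives $|gz-g\rho|\leq|z|/r(g)$ for $|z|<r(g)$. Hence
\begin{equation}
\label{radius}
r(g)\leq\frac{C}{\|D_\rho g\|},\qquad\qquad r(sg)\geq\frac{r(g)}{\Lambda(g\rho)}\quad(s\in\Sigma'),
\end{equation}
where $C$ depends only on the chart. Put $\Lambda_0=\max_Z\Lambda$.

We claim that for every $r_0\in(0,r(e))$ there are $g\in\Gamma$ and $s\in\Sigma'$ with
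\begin{equation}
\label{drop}
g\rho\in Z,\qquad r(g)\leq r_0,\qquad r(sg)\leq e^{-\epsilon}r(g).
\end{equation}
Suppose not. Take a path as in the statement, with $n$ so large that $r(g_p)\leq r_0$. Let $l$ be the last index with $r(g_l)>r_0$. For $l\leq i<p$, we bound $\log(r(g_i)/r(g_{i+1}))$ as follows. If $g_i\rho\notin Z$, it is at most $\log\Lambda(g_i\rho)$. If $g_i\rho\in Z$, it is at most $\log\Lambda_0$ when $i=l$, and at most $\epsilon$ when $i>l$. Summing,
$$\log\frac{r_0}{r(g_p)}\leq\log\Lambda_0+\frac n2.$$
Since $r(g_p)\leq C2^{-n}$ and $\log2>\frac12$, this fails for large $n$. The claim follows.

Take pairs $(g,s)$ satisfying \eqref{drop} with $r_0\to0$, and consider the holomorphic maps
$$G_g(w)=g\big(r(g)w\big),\qquad|w|<1.$$
Their values are within distance $1$ of $Z$. So a subsequence converges locally uniformly to a holomorphic map $G$, with $G(0)\in Z\subset\DD$.

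The map $G$ is not constant. Indeed $r(sg)<1$, so there is $z$ with $|z|=r(sg)$ and $|sgz-sg\rho|=1$. As $|z|<r(g)$, the point $gz$ lies in the unit ball centred at $g\rho$, and so $|gz-g\rho|\geq1/\Lambda_0$. This shows that
$$\max_{|w|\leq e^{-\epsilon}}|G_g(w)-G_g(0)|\geq1/\Lambda_0,$$
an inequality which passes to the limit.

Suppose that $\rho$ is a density point of $\AH$. Since $\AH$ is invariant and $r(g)\to0$, the proportion of the unit ball which $G_g$ sends into $\AH$ tends to $1$. As $\AH$ is closed in $\C^N$, all the values of $G$ lie in $\AH$. This contradicts Lemma \ref{rigid}.
\end{proof}

\subsection{Doubly degenerate groups}

\begin{proposition}
\label{doubly}
The set $\DD$ has measure zero.
\end{proposition}

\begin{proof}
Suppose that $\mu(\DD)>0$.

\vspace{2mm}

\noindent\textit{Step 1: a sparse cross-section.} Every $\rho\in\DD$ has a visit, so after renumbering we have $\mu(\Cu_1\cap\DD)>0$. Choose a compact set $A_0\subset\Cu_1\cap\DD$ of positive measure whose points have trivial stabilisers. For each $\rho\in A_0$ there is a finite symmetric set $\Phi\subset\Gamma$, containing $e$, such that
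\begin{itemize}
\item[(a)] every visit $(g,j)$ of $\rho$ whose wall meets $K(e)$ has $g\in\Phi$;
\item[(b)] the conclusion of Proposition \ref{expansion} holds.
\end{itemize}
There are countably many finite subsets of $\Gamma$, so a single $\Phi$ works on a subset of positive measure. Inside that subset choose a compact set $A$ of positive measure, so small that
\begin{equation}
\label{sparse}
gA\cap A=\emptyset\qquad\text{for all }g\in\Phi\Phi\setminus\{e\}.
\end{equation}
Put $\Sigma'=\Sigma\cup\Phi$, and let $\Lambda$ be the associated function.

A \textit{return} of $\rho\in\DD$ is an element $a\in\Gamma$ with $a\rho\in A$. The wall of a visit $(g,j)$ meets the wall of at most one return. Indeed, if it meets $K(a)$ and $K(a')$, then (a), applied to $a\rho$ and $a'\rho$, gives $ga^{-1},ga'^{-1}\in\Phi$. So $a'a^{-1}\in\Phi\Phi$, and $a=a'$ by \eqref{sparse}. In particular the walls of the returns are pairwise disjoint, hence linearly ordered. Only finitely many of them lie between two given walls, since they all meet a fixed arc joining these two.

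\vspace{2mm}

\noindent\textit{Step 2: averaging over visits.} For $\rho\in A$ and $n\geq1$, let $W_n(\rho)$ be the set of visits $b$ such that fewer than $n$ walls of returns lie strictly between $K(e)$ and $K(b)$ for the order $<$. We claim that for every Borel function $\psi\geq0$,
\begin{equation}
\label{kac}
\int_A\sum_{b\in W_n(\rho)}\psi(b\rho)\,d\mu(\rho)\leq(2n+1)\sum_j\int_{\Cu_j\cap\DD}\psi\,d\mu.
\end{equation}
This is a version of Kac's lemma. In the term $b=(g,j)$, make the measure-preserving change of variable $\rho'=g\rho$. The left side becomes $\sum_j\int_{\Cu_j\cap\DD}\psi\,\nu_j\,d\mu$. Here $\nu_j(\rho')$ counts the returns $a=g^{-1}$ of $\rho'$ such that fewer than $n$ walls of returns lie strictly between $K(a)$ and the wall $K(e,j)$ of $\rho'$. At most one such $K(a)$ meets $K(e,j)$, at most $n$ lie above it, and at most $n$ lie below it. This proves \eqref{kac}.

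Taking $\psi=1$, we find that for almost every $\rho\in A$ all the sets $W_n(\rho)$ are finite. Such a $\rho$ has infinitely many returns on each side of $K(e)$. Otherwise the infinitely many visits on that side, given by Lemma \ref{chain}, would all belong to one $W_n(\rho)$. We number the returns $(a_n)_{n\in\Z}$ in the order of their walls, with $a_0=e$. In Steps 3 and 4, $\rho$ is such a point.

\vspace{2mm}

\noindent\textit{Step 3: expansion.} Take a unit vector $v\in T_\rho X$ and put $t_n=|Da_n(v)|$. By \eqref{sparse}, the elements $a_{n\pm1}a_n^{-1}$ are not in $\Phi$. So (b), applied to $a_n\rho$, gives
$$4t_n\leq t_{n-1}+t_{n+1}\qquad(n\in\Z).$$
One of $t_1,t_{-1}$ is at least $2t_0$; by symmetry, say $t_1$. If $t_n\geq2t_{n-1}$, then $t_{n+1}\geq4t_n-t_{n-1}\geq2t_n$. Hence
\begin{equation}
\label{growth}
\|D_\rho a_n\|\geq2^n\qquad\text{for all }n\geq1.
\end{equation}

\vspace{2mm}

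\noindent\textit{Step 4: a path from $e$ to $a_n$.} Apply Lemma \ref{chain} to $U^-(K(e))$ and $U^+(K(a_n))$, obtaining visits $b_0,\dots,b_p$. Let $i_0$ be the last index whose wall meets $K(e)$. All later walls lie above $K(e)$, since their union is connected and contains $K(b_p)$. By Step 1 the wall $K(b_{i_0})$ misses $K(a_n)$, so it lies below it. Let $i_1>i_0$ be the first index after $i_0$ whose wall meets $K(a_n)$. The walls with $i_0\leq i<i_1$ lie below $K(a_n)$.

So for $i_0\leq i\leq i_1$, the wall $K(b_i)$ is neither below $K(e)$ nor above $K(a_n)$. The only returns whose walls can lie between $K(e)$ and $K(b_i)$ are therefore $a_1,\dots,a_{n-1}$. Thus all the visits
$$(e,1),\ b_{i_0},\ \dots,\ b_{i_1},\ (a_n,1)$$
belong to $W_n(\rho)$. Their first coordinates form a $\Sigma'$-path from $e$ to $a_n$: the first and last steps lie in $\Phi$ by (a), and the others lie in $\Sigma$. After erasing loops, no visit occurs twice. The same construction gives a path from $e$ to $a_{-n}$.

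\vspace{2mm}

\noindent\textit{Step 5: conclusion.} By Theorem \ref{finitevolume} and the inner regularity of $\mu$, there are $\epsilon>0$ and a non-empty compact set $Z\subset\DD$ such that the function $\psi=\epsilon+\mathbf 1_{X\setminus Z}\log\Lambda$ satisfies
$$\sum_j\int_{\Cu_j\cap\DD}\psi\,d\mu<\frac{\mu(A)}4.$$
By \eqref{kac} and Fatou's lemma,
$$\int_A\liminf_{n\to\infty}\frac1n\sum_{b\in W_n(\rho)}\psi(b\rho)\,d\mu(\rho)<\frac{\mu(A)}2.$$
So for $\rho$ in a subset of $A$ of positive measure, we have $\sum_{b\in W_n(\rho)}\psi(b\rho)\leq n/2$ for infinitely many $n$. By \eqref{growth} and Step 4, almost every such $\rho$ satisfies the hypothesis of Lemma \ref{criterion}. We have found a subset of $\AH$ of positive measure containing no density point of $\AH$, which contradicts the Lebesgue density theorem.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
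The set $\AH\setminus\QF$ is the union of $\AH\setminus\AH^\circ$, $\SD$ and $\DD$. These are null by \eqref{accidental} and Propositions \ref{singly} and \ref{doubly}.

The argument for \eqref{accidental} also shows that almost every $\rho\in X$ is faithful. So almost every $\rho\notin\QF$ has non-discrete image. This image is Zariski dense, so the Lie algebra of its closure is either $\mathfrak{sl}(2,\C)$ or a real form of it. In the second case all squared traces are real, which happens only on a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slices}]
Let $\mathcal P\to\T$ be the holomorphic affine bundle of marked projective structures whose Schwarzian derivative, relative to the Fuchsian structure, has at most simple poles at the punctures. Its fibres are copies of $\C^m$, and the holonomy map $\mathrm{hol}:\mathcal P\to\C^N$ is holomorphic. Simultaneous uniformisation gives a holomorphic open embedding $\sigma:\T\times\overline\T\to\mathcal P$ over the first factor, such that $\mathrm{hol}\circ\sigma$ is a biholomorphism onto $\QF$. Here $\overline\T$ is the Teichm\"uller space of $S$ with the opposite orientation. By definition $B_Y=\sigma(\{Y\}\times\overline\T)$, and by \cite{Bers} the holonomy of a point of $\partial B_Y$ lies in $\AH\setminus\QF$.

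Let $\mathcal U$ be the component of the open set $\mathrm{hol}^{-1}(X)$ which contains the image of $\sigma$. It contains all the $\partial B_Y$. The Jacobian of $\mathrm{hol}:\mathcal U\to X$ is not identically zero, so preimages of null sets are null. By Theorem \ref{main}, the union of the $\partial B_Y$ is null in $\mathcal P$. Fubini's theorem gives the first assertion.

If $m=1$, then $\T$ is a disc and $\mathcal P$ is holomorphically trivial. Pick $Y_0$ such that $\partial B_{Y_0}$ has zero area. The maps $\sigma(Y_0,Y')\mapsto\sigma(Y,Y')$ form a holomorphic motion of $B_{Y_0}\subset\C$ parametrised by $Y\in\T$. By S{\l}odkowski's theorem \cite{Slodkowski}, each of them extends to a quasiconformal homeomorphism of $\C$. This homeomorphism sends $\partial B_{Y_0}$ onto $\partial B_Y$, and it preserves sets of zero area.
\end{proof}

\section{Further comments and open questions}

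\paragraph*{\bf The analogy with dilation tori}
The table shows how the ingredients of \cite{Ghazouani} match those used here.

\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{Dilation tori} & \textbf{Surface group representations}\\
\hline
Teichm\"uller flow & Action of the mapping class group\\
\hline
$\mathrm{SL}(2,\R)$-invariant measure & Goldman's volume\\
\hline
Minimal vertical foliations & Degenerate groups\\
\hline
Tori whose cylinders have small angle & Groups dominated by a point of a Siegel set\\
\hline
A cylinder appears in the zoom & A forbidden deformation appears in the zoom\\
\hline
\end{tabular}
\end{center}

\vspace{2mm}

\noindent For dilation tori the zoom is a projective map of the circle of directions, so its distortion is explicit. Here it is a polynomial map of unbounded degree. This is why we needed a logarithmic moment in addition to the finiteness of the volume.

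\vspace{3mm}

\paragraph*{\bf Particular slices}
Our argument uses the invariant volume of the whole of $X$. When $m\geq2$ it does not give the measure of the boundary of a prescribed Bers slice. For the same reason it does not apply to the Maskit slice or to Schottky space.

\begin{question}
Does $\partial B_Y$ have measure zero for every $Y$? More generally, is the boundary of the quasiconformal deformation space of every geometrically finite Kleinian group a null set?
\end{question}

\paragraph*{\bf Hausdorff dimension}
The proof of Proposition \ref{doubly} is by contradiction and gives no rate.

\begin{question}
Is the Hausdorff dimension of $\partial\QF$ strictly less than $4m$?
\end{question}

\end{document}
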